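\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{repclass}{Theorem \ref{th:class}}
\newtheorem*{repext}{Corollary \ref{cor:tridisc}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\re}{\operatorname{Re}}
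\newcommand{\im}{\operatorname{Im}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}

\title[Rational dilation and planar convex sets]{Rational dilation on complexifications\\ of planar convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article constructs new domains in $\C^2$ on which And\^o's dilation theorem has an analogue. To a planar convex body $K$ we attach the domain $G_K=\{(f+\bar fp,p)\mid f\in\inter K,\ |p|<1\}$. We prove that a commuting pair of operators with $\overline{G_K}$ as a spectral set has a normal boundary dilation. Two of these domains are biholomorphic exactly when the convex bodies are related by an orientation-preserving projective map. None is biholomorphic to the bidisc, and only ellipses give the symmetrized bidisc. Thus rational dilation holds on an infinite-dimensional family of inequivalent domains. The proof places the defects of the pair in the cone generated by a matrix convex set.

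Polygons give algebraic surfaces in polydiscs that are not retracts, although all bounded holomorphic functions extend from them with the same norm. In particular, the surface $x+y+z=xy+yz+zx$ in the tridisc has the norm-preserving extension property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the classical theory of a single operator, a scalar inequality already implies a structure theorem. If $T$ satisfies von Neumann's inequality on the unit disc $\D$, then by Sz.-Nagy's theorem its powers are compressions of the powers of a unitary. The inequality then holds for polynomials with matrix coefficients as well. And\^o \cite{An} proved the same for commuting pairs and the bidisc, and Parrott \cite{Pa} showed that it fails for triples and the tridisc.

These theorems govern function theory too. And\^o's theorem underlies Pick interpolation on the bidisc \cite{Ag90}. It is also the main tool in the description of the subvarieties of the bidisc from which bounded holomorphic functions extend with the same norm \cite{AM03}. Few other domains are known to support such a theory. In this article we obtain one from every planar convex body.

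\subsection{Spectral sets and rational dilation}
We write $\M_m$ for the complex $m\times m$ matrices and $\T$ for the unit circle. Inner products are linear in the first variable.

\begin{definition}
Let $X\subseteq\C^d$ be compact and polynomially convex, and let $T$ be a commuting $d$-tuple of bounded operators on a Hilbert space $H$.

(a) $X$ is a \textbf{spectral set} for $T$ if $\|q(T)\|\le\sup_X|q|$ for all polynomials $q$. It is a \textbf{complete spectral set} if the same holds for polynomials with matrix coefficients.

(b) A \textbf{normal dilation} of $T$ is a commuting tuple $N$ of normal operators together with an isometry $J$ such that $q(T)=J^*q(N)J$ for all polynomials $q$.

(c) \textbf{Rational dilation holds} on $X$ if every tuple with $X$ as a spectral set has a normal dilation with joint spectrum in the Shilov boundary of $X$.
\end{definition}

By the Oka--Weil theorem, using rational functions with poles off $X$ leads to the same notions. By Arveson's theorem \cite{Ar}, (c) says that $X$ is a complete spectral set whenever it is a spectral set.

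Besides the disc and the bidisc, rational dilation holds on the annulus (Agler \cite{Ag85}) and on the symmetrized bidisc $\mathbb G=\{(z+w,zw)\mid z,w\in\D\}$ (Agler--Young \cite{AY00,AY03}, see also \cite{BPS}). The subsequent results have been negative. They concern triply connected planar domains \cite{DM,AHR}, many norm balls \cite{MPV}, the tetrablock \cite{MR}, the pentablock and hexablock \cite{mu}, and the symmetrized polydiscs in three or more variables \cite{sym}. The problem of finding further domains on which rational dilation holds is recorded, for example, in \cite[Section 1]{MPV}. The list of positive cases in the recent paper \cite{mu} still consists of the four domains above.

\subsubsection{Norm-preserving extensions}
A subvariety $V$ of a domain $\Omega$ has the \textbf{extension property} if every bounded holomorphic function on $V$ extends holomorphically to $\Omega$ with the same supremum norm. Holomorphic retracts of $\Omega$ have this property. Agler and McCarthy \cite{AM03} proved that in the bidisc there are no other relatively polynomially convex examples. In $\mathbb G$ there are others \cite{ALY}. For the tridisc the question was taken up in \cite{KM20}, and it leads to the surface
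\begin{equation}\label{eq:K}
\mathcal K=\{(x,y,z)\in\D^3\mid x+y+z=xy+yz+zx\}.
\end{equation}
Kosi\'nski and Zwonek \cite{KZ} showed that $\mathcal K$ is not a retract but inherits its Carath\'eodory distance from $\D^3$, which is necessary for the extension property. Kosi\'nski and McCarthy \cite{KM} showed that it is essentially the only algebraic subset of the tridisc with this behaviour. Whether $\mathcal K$ has the extension property was left open, and we know of no earlier answer.

\subsubsection{Matrix convex sets and their cones}
Klep and \v Strekelj \cite{KS}, building on Hartz and Lupini \cite{HL}, study a matrix convex set through the ordinary convex sets of pairs $(\gamma^*\gamma,\gamma^*F\gamma)$, where $F$ ranges over the matrix convex set. The point $F$ is recovered from the pair by a Douglas-type factorization. In this way classical results, notably Straszewicz's theorem on exposed points, yield statements about matrices.

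We consider pairs of the same form for the largest matrix convex set with a given first level. A \textbf{convex body} will mean a compact convex set $K\subseteq\C$ with $0\in\inter K$.

\begin{definition}\label{def:cone}
For a Hilbert space $H$, let $\Gamma_H(K)$ be the set of all pairs $(\gamma^*\gamma,\gamma^*F\gamma)$, where $\gamma$ is a bounded operator from $H$ to a Hilbert space $E$, and $F$ is a bounded operator on $E$ with numerical range contained in $K$.
\end{definition}

Compared with the sets $\Gamma_n$ of \cite{KS}, we drop the normalization $\tr(\gamma^*\gamma)=1$ and allow infinite dimensions.

\subsection{Main results}
For a convex body $K$ put
\begin{align*}
G_K&=\{(f+\bar fp,\,p)\mid f\in\inter K,\ |p|<1\},\\
X_K&=\{(f+\bar fp,\,p)\mid f\in K,\ |p|\le1\},\\
bX_K&=\{(f+\bar fp,\,p)\mid f\in K,\ |p|=1\}.
\end{align*}
Then $G_K$ is a bounded domain in $\C^2$ with closure $X_K$. If $K$ is the closed unit disc, then $G_K=\mathbb G$ \cite{AY03,BPS}.

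\begin{thmA}\label{thmA}
For every convex body $K$, the set $X_K$ is polynomially convex and rational dilation holds on it. The domain $G_K$ is never biholomorphic to $\D^2$, and it is biholomorphic to $\mathbb G$ only if $K$ is an ellipse.
\end{thmA}

The first sentence is proved as Proposition \ref{pr:nec} and Theorem \ref{th:dil}. The point is that scalar inequalities alone place the pair $(I-P^*P,\,S-S^*P)$ in the cone $\Gamma_H(K)$. The operator $F$ so obtained is the coefficient of the dilation. When $K$ is the disc, $F$ is the fundamental operator of Bhattacharyya, Pal and Shyam Roy \cite{BPS}, and we build the dilation from it as in \cite{AY03,BPS}. Our contribution at this step is to show that the disc can be replaced by any convex body, so that no circular symmetry is needed.

\subsubsection{Bounded holomorphic functions}
Theorem \ref{th:pick} solves the matrix-valued Pick problem on $G_K$ in terms of explicit linear fractional functions $\Phi_b$, indexed by the extreme points of the polar of $K$. It gives a biholomorphically invariant form of Theorem \ref{thmA} (Corollary \ref{cor:hinf}). This applies in particular to a convex domain, namely the tube over a triangle.

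\subsubsection{Exposed points and classification}
Let $C_K=\{t(\re f,\im f,1)\mid t>0,\ f\in\inter K\}$. Write $K\sim L$ if a linear map of $\R^3$ with positive determinant takes $C_K$ onto $C_L$.

\begin{repclass}
The domains $G_K$ and $G_L$ are biholomorphic if and only if $K\sim L$. None of them is biholomorphic to $\D^2$.
\end{repclass}

Convex bodies are thus identified only by an eight-dimensional group, and the family of domains is infinite-dimensional. The proof shows that exposed points single out the functions $\Phi_b$ intrinsically. Straszewicz's theorem provides enough of them to recover $K$.

\subsubsection{Extension sets in polydiscs}
A polygon with $N$ sides gives an algebraic surface in $\D^N$ that has the extension property and is not a retract (Theorem \ref{th:ext}). The triangle gives the following.

\begin{repext}
Every bounded holomorphic function $\mathcal K\to\M_m$ extends to $\D^3$ with the same supremum norm, and $\mathcal K$ is not a retract of $\D^3$.
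\end{repext}

We do not claim that the $G_K$ exhaust the remaining domains on which rational dilation holds.

\subsection{Reader's guide}
Section \ref{sec:prelim} describes the cone $\Gamma_H(K)$ and the domains $G_K$ by inequalities. Section \ref{sec:dil} proves the dilation theorem, and Section \ref{sec:pick} derives the interpolation theorem. Section \ref{sec:class} classifies the domains and completes the proof of Theorem \ref{thmA}. Section \ref{sec:ext} treats norm-preserving extensions.

\section{Preliminaries}\label{sec:prelim}

We recall some convexity and characterize the cone of Definition \ref{def:cone}. We then collect the elementary properties of $G_K$.

The \textbf{polar} of a convex body $K$ is the convex body
\[
K^\circ=\{b\in\C\mid \re(\bar bf)\le1\text{ for all }f\in K\},
\]
and $K^{\circ\circ}=K$. A point of a compact convex set in $\R^d$ is \textbf{exposed} if it is the unique maximizer of a real linear functional. Such a set is the convex hull of its extreme points. By Straszewicz's theorem \cite[Theorem 18.6]{Ro}, its exposed points are dense in its extreme points.

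\begin{lemma}\label{le:cone}
Let $\Delta,Y$ be bounded operators on $H$ with $\Delta=\Delta^*$. Then $(\Delta,Y)\in\Gamma_H(K)$ if and only if $\re(\bar bY)\preceq\Delta$ for all $b\in K^\circ$. In this case one can take $\gamma=\Delta^{1/2}$, with $E$ the closure of its range.
\end{lemma}

\begin{proof}
If $F$ has numerical range in $K$, then $\re(\bar bF)\preceq I$ for $b\in K^\circ$. This gives one implication.

Conversely, $b=0$ gives $\Delta\succeq0$. Let $\gamma=\Delta^{1/2}$. Since $K^\circ$ contains a disc about $0$, there is a $c$ with $|\ip{Y\xi}{\xi}|\le c\|\gamma\xi\|^2$ for all $\xi$. Polarization gives $|\ip{Y\xi}{\eta}|\le c(\|\gamma\xi\|^2+\|\gamma\eta\|^2)$. Replacing $(\xi,\eta)$ by $(t\xi,\eta/t)$ and optimizing over $t>0$, we get $|\ip{Y\xi}{\eta}|\le2c\|\gamma\xi\|\|\gamma\eta\|$. Hence $Y=\gamma^*F\gamma$ for a bounded operator $F$ on $E$. By density, $\re(\bar bF)\preceq I$ for all $b\in K^\circ$. So the numerical range of $F$ lies in $K^{\circ\circ}=K$.
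\end{proof}

\subsection{Defining inequalities}
For $b\in\C$ and points $\lambda=(s,p)$, $\mu=(s',p')$ of $\C^2$ put
\[
\Phi_b(s,p)=\frac{2p-bs}{2-\bar bs},\qquad
h_b(\lambda,\mu)=1-\bar pp'-\tfrac12\bar b(s'-\bar sp')-\tfrac12b(\bar s-\bar ps').
\]
For $|b|=1$ the $\Phi_b$ are, up to rotation, the functions used by Agler and Young on $\mathbb G$. Expanding both sides shows that
\begin{equation}\label{eq:id}
\overline{(2-\bar bs)}\,(2-\bar bs')-\overline{(2p-bs)}\,(2p'-bs')=4h_b(\lambda,\mu).
\end{equation}
The terms containing $|b|^2$ cancel, so that $h_b$ is a real affine function of $b$. On the diagonal we write
\[
h_b(s,p)=1-|p|^2-\re\big(\bar b(s-\bar sp)\big).
\]
If $s=f+\bar fp$, then $s-\bar sp=(1-|p|^2)f$, and so
\begin{equation}\label{eq:hb}
h_b(f+\bar fp,p)=(1-|p|^2)\big(1-\re(\bar bf)\big).
\end{equation}
For $|p|<1$ every $s\in\C$ equals $f+\bar fp$ for exactly one $f$. Let $\Sigma_K$ denote the projection of $X_K$ to the first coordinate.

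\begin{lemma}\label{le:domain}
Let $K$ be a convex body.
\begin{enumerate}[\rm(a)]
\item $G_K=\{\lambda\mid h_b(\lambda)>0\text{ for all }b\in K^\circ\}$. For $b\in K^\circ$, the function $\Phi_b$ maps $G_K$ holomorphically into $\D$.
\item $\Sigma_K$ is compact with connected complement. If $b\in\inter K^\circ$, then $2-\bar bs\ne0$ on $\Sigma_K$, and $|\Phi_b|\le1$ on $X_K$.
\item $X_K=\{(s,p)\mid s\in\Sigma_K,\ h_b(s,p)\ge0\text{ for all }b\in K^\circ\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This follows from $h_0=1-|p|^2$, \eqref{eq:hb} and \eqref{eq:id}.

(b) The set $\Sigma_K$ is the union of the discs $|s-f|\le|f|$ over $f\in K$. Hence
\begin{equation}\label{eq:sigma}
s\in\Sigma_K\iff |s|^2\le2\re(\bar sf)\text{ for some }f\in K.
\end{equation}
It is compact and star-shaped about $0$, so its complement is connected. If $\bar bs=2$ with $s\in\Sigma_K$, then $b=2s/|s|^2$. By \eqref{eq:sigma}, $\re(\bar bf)\ge1$ for some $f\in K$, so $b\notin\inter K^\circ$. The bound on $\Phi_b$ follows from \eqref{eq:id} and \eqref{eq:hb}.

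(c) The inclusion $\subseteq$ follows from \eqref{eq:hb}. Let $(s,p)$ belong to the right-hand side. Then $|p|\le1$. If $|p|<1$, then \eqref{eq:hb} gives $s=f+\bar fp$ with $f\in K$. If $|p|=1$, then $s=\bar sp$, because $K^\circ$ is a neighbourhood of $0$. For $s=0$ take $f=0$. Otherwise $p=s/\bar s$. Shrinking the $f$ in \eqref{eq:sigma} towards $0$, we find $f\in K$ with $2\re(\bar sf)=|s|^2$. This says that $f+\bar fp=s$.
\end{proof}

Any three of the functions $\Phi_b$ satisfy an algebraic relation. Indeed, $z_j=\Phi_{b_j}(s,p)$ means that the vector $(2,-2p,s)$ is annihilated by the row
\begin{equation}\label{eq:row}
(z_j,\ 1,\ b_j-\bar b_jz_j).
\end{equation}
Put $\alpha_1=b_3-b_2$, $\alpha_2=b_1-b_3$ and $\alpha_3=b_2-b_1$. The determinant of the rows \eqref{eq:row} for $j=1,2,3$ vanishes precisely when
\begin{equation}\label{eq:three}
\alpha_1z_1+\alpha_2z_2+\alpha_3z_3+\bar\alpha_1z_2z_3+\bar\alpha_2z_3z_1+\bar\alpha_3z_1z_2=0.
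\end{equation}

\subsection{A projective model}
For $v\in\C^3$ let $n(v)=\re v\times\im v\in\R^3$. Then $n(cv)=|c|^2n(v)$ for $c\in\C$, and $n(gv)=(g^{T})^{-1}n(v)$ for $g\in SL_3(\R)$. For a cone $C\subseteq\R^3\setminus\{0\}$ put
\[
G(C)=\{[v]\in\C P^2\mid n(v)\in C\}.
\]
Projectively invariant complexifications of real convex sets go back to Lempert \cite{Le}. In the affine coordinates
\[
s=\frac{-2v_3}{v_1-iv_2},\qquad p=\frac{v_1+iv_2}{v_1-iv_2},
\]
a direct computation gives
\[
1-|p|^2=\frac{4n_3}{|v_1-iv_2|^2},\qquad s-\bar sp=\frac{4(n_1+in_2)}{|v_1-iv_2|^2}.
\]
Since $n_3>0$ forces $v_1-iv_2\neq0$, these coordinates identify $G(C_K)$ with $G_K$. The origin corresponds to $v=(1,i,0)$.

\begin{lemma}\label{le:proj}
If $K\sim L$, then $G_K$ and $G_L$ are biholomorphic. For every $\lambda\in G_K$ there are a convex body $L\sim K$ and a biholomorphism $G_K\to G_L$ sending $\lambda$ to $0$.
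\end{lemma}

\begin{proof}
If $\det A=1$, then $(A^T)^{-1}$ maps $G(C)$ onto $G(AC)$. This proves the first claim, since a positive multiple of $A$ has the same effect on cones.

Let $\lambda=[v]$, and let $M$ be the matrix with columns $\re v$, $\im v$ and $e_3/n_3(v)$. Then $\det M=1$ and $M^{-1}v=(1,i,0)$. The map $M^T$ multiplies the third coordinate by a positive number and sends $n(v)$ to $e_3$. Hence $M^TC_K=C_L$ for a convex body $L$, and $M^{-1}$ is the required map.
\end{proof}

\begin{example}\label{ex:tube}
Let $K$ be a triangle. A linear map of positive determinant takes $C_K$ to the open positive orthant. For that cone, $G(C)$ is the set on which $v_2/v_1$, $v_3/v_2$ and $v_1/v_3$ have positive imaginary part. Their product is $1$, so their arguments in $(0,\pi)$ add up to $2\pi$. Taking logarithms, we see that $G_K$ is biholomorphic to the convex tube
\[
\{\zeta\in\C^2\mid \im\zeta_1<\pi,\ \im\zeta_2<\pi,\ \im\zeta_1+\im\zeta_2>\pi\}.
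\]
\end{example}

\section{Rational dilation}\label{sec:dil}

In this section we prove the first part of Theorem \ref{thmA}. Proposition \ref{pr:nec} passes from the scalar inequalities to the cone $\Gamma_H(K)$, and Theorem \ref{th:dil} passes from the cone to a dilation.

\subsection{From spectral sets to the cone}

\begin{proposition}\label{pr:nec}
Let $S,P$ be commuting operators on $H$ with $\|q(S,P)\|\le\sup_{X_K}|q|$ for all polynomials $q$. Then
\begin{equation}\label{eq:cond}
\sigma(S)\subseteq\Sigma_K\qquad\text{and}\qquad(I-P^*P,\ S-S^*P)\in\Gamma_H(K).
\end{equation}
In particular, $X_K$ is polynomially convex.
\end{proposition}

\begin{proof}
Let $a\notin\Sigma_K$. By Lemma \ref{le:domain}(b) and Runge's theorem, there are polynomials $q_n(s)$ converging to $(a-s)^{-1}$ uniformly on $\Sigma_K$. By hypothesis $q_n(S)$ is a Cauchy sequence and $(a-S)q_n(S)\to I$. So $a-S$ is invertible, and $q_n(S)$ converges to its inverse.

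For $b\in\inter K^\circ$ it follows that $2-\bar bS$ is invertible and
\[
\|(2P-bS)(2-\bar bS)^{-1}\|\le\sup_{X_K}|\Phi_b|\le1.
\]
As in \eqref{eq:id}, we obtain
\begin{align*}
0&\preceq(2-\bar bS)^*(2-\bar bS)-(2P-bS)^*(2P-bS)\\
&=4(I-P^*P)-4\re\big(\bar b(S-S^*P)\big).
\end{align*}
By continuity this holds for all $b\in K^\circ$, and Lemma \ref{le:cone} gives \eqref{eq:cond}.

For $H=\C$, this says that a point of the polynomial hull of $X_K$ satisfies the conditions of Lemma \ref{le:domain}(c). Hence it lies in $X_K$.
\end{proof}

\subsection{From the cone to a dilation}

\begin{theorem}\label{th:dil}
Let $K$ be a convex body and let $S,P$ be commuting operators on $H$. The following are equivalent:
\begin{enumerate}[\rm(a)]
\item $X_K$ is a spectral set for $(S,P)$;
\item condition \eqref{eq:cond} holds;
\item $(S,P)$ has a normal dilation with joint spectrum in $bX_K$;
\item $X_K$ is a complete spectral set for $(S,P)$.
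\end{enumerate}
\end{theorem}

\begin{proof}
The implications (c)$\Rightarrow$(d)$\Rightarrow$(a) are clear, and (a)$\Rightarrow$(b) is Proposition \ref{pr:nec}. Assume (b). By Lemma \ref{le:cone},
\[
I-P^*P=\gamma^*\gamma,\qquad S-S^*P=\gamma^*F\gamma,
\]
where $\gamma:H\to E$ has dense range and $F$ has numerical range in $K$. We claim that
\begin{equation}\label{eq:fund}
\gamma S=F\gamma+F^*\gamma P.
\end{equation}
Indeed, since $S$ and $P$ commute,
\[
\gamma^*(F\gamma+F^*\gamma P)=S-S^*P+(S^*-P^*S)P=(I-P^*P)S=\gamma^*\gamma S,
\]
and $\gamma^*$ is injective. We now construct the dilation in two parts.

\emph{The shift part.} On $L^2(\T,E)$ let $N_1$ and $N_2$ be multiplication by $F+F^*\zeta$ and by $\zeta$. For $\zeta\in\T$, the operator $F+F^*\zeta$ is a scalar multiple of a self-adjoint operator. Its numerical range, and hence its spectrum, lies in the compact set $\{f+\bar f\zeta\mid f\in K\}$. So $N=(N_1,N_2)$ is a commuting normal pair with $\|q(N)\|\le\sup_{X_K}|q|$ for all polynomials $q$. As $X_K$ is polynomially convex and $N_2$ is unitary, the joint spectrum of $N$ lies in $bX_K$.

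Let $\Pi$ be the projection onto the closed span of the subspaces $\zeta^{-n}E$, $n\ge0$. Define
\begin{equation}\label{eq:J}
J_0\xi=\sum_{n\ge0}\zeta^{-n}\gamma P^n\xi,\qquad\text{so that}\qquad\|J_0\xi\|^2=\|\xi\|^2-\lim_n\|P^n\xi\|^2.
\end{equation}
Then $J_0P=\Pi N_2J_0$, and $J_0S=\Pi N_1J_0$ by \eqref{eq:fund}. The kernel of $\Pi$ is invariant under $N_1$ and $N_2$. Therefore
\begin{equation}\label{eq:part0}
J_0\,q(S,P)=\Pi\,q(N)J_0
\end{equation}
for every polynomial $q$.

\emph{The unitary part.} Since $P$ is a contraction, the limit $[\xi,\eta]=\lim_n\ip{P^n\xi}{P^n\eta}$ exists and is a semi-inner product. Let $H_1$ be the associated Hilbert space and $J_1:H\to H_1$ the canonical map. If $T$ commutes with $P$, then $[T\xi,T\xi]\le\|T\|^2[\xi,\xi]$, so $T$ induces an operator $\hat T$ on $H_1$. The operator $\hat P$ is an isometry. Let $U$ be its minimal unitary extension, acting on the closure $H_2$ of the increasing union of the spaces $U^{-n}H_1$. The formula
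\[
\tilde T\,U^{-n}x=U^{-n}\hat Tx\qquad(x\in H_1)
\]
defines a unital contractive homomorphism $T\mapsto\tilde T$ from the commutant of $P$ to the operators on $H_2$, with $\tilde P=U$. Put $R=\tilde S$. Then
\begin{equation}\label{eq:part1}
J_1\,q(S,P)=q(R,U)J_1.
\end{equation}
The resolvents of $S$ commute with $P$, so $\sigma(R)\subseteq\sigma(S)\subseteq\Sigma_K$.

By \eqref{eq:J}, $\gamma P^n\xi\to0$ for every $\xi$. Hence
\begin{align*}
\ip{(R-R^*U)J_1\xi}{J_1\eta}&=\lim_n\ip{(S-S^*P)P^n\xi}{P^n\eta}\\
&=\lim_n\ip{F\gamma P^n\xi}{\gamma P^n\eta}=0.
\end{align*}
The operator $R-R^*U$ commutes with the unitary $U$. So its compression to each $U^{-n}H_1$ vanishes, and $R=R^*U$. Thus $R^*=RU^*$ commutes with $R$, and $(R,U)$ is a commuting normal pair. A point $(s,p)$ of its joint spectrum satisfies $|p|=1$, $s=\bar sp$ and $s\in\Sigma_K$. All $h_b$ vanish at such a point, so it lies in $bX_K$ by Lemma \ref{le:domain}(c).

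Finally, $J\xi=(J_0\xi,J_1\xi)$ is an isometry by \eqref{eq:J}. Equations \eqref{eq:part0} and \eqref{eq:part1} give
\[
q(S,P)=J^*\big(q(N)\oplus q(R,U)\big)J,
\]
which proves (c).
\end{proof}

\begin{remark}
(a) The set $bX_K$ is the Shilov boundary of $X_K$. It is a boundary by the maximum principle on the discs $p\mapsto(f+\bar fp,p)$. Each fibre of $X_K$ over a point $p_0\in\T$ is a peak set, for the function $(1+\bar p_0p)/2$. The fibre is a line segment, on which the polynomials are dense in the continuous functions. So all of its points are peak points.

(b) By Lemma \ref{le:cone}, the second condition in \eqref{eq:cond} need only be tested at the extreme points of $K^\circ$. For a polygon it consists of one operator inequality for each side.
\end{remark}

\section{Bounded holomorphic functions}\label{sec:pick}

We now pass from polynomials to arbitrary bounded holomorphic functions on $G_K$. Lemma \ref{le:matrix} provides the necessary inequality for matrices. The interpolation theorem then follows by Agler's separation and lurking isometry arguments \cite{Ag90}. For $\mathbb G$, results of this kind are in \cite{AY17,BS}.

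\subsection{An inequality for matrices}
Suppose $H$ is finite-dimensional and spanned by joint eigenvectors of $(S,P)$, with joint eigenvalues in $G_K$. For $\varphi:G_K\to\M_m$, the operator $\varphi(S,P)$ on $\C^m\otimes H$ sends $x\otimes\xi$ to $\varphi(\lambda)x\otimes\xi$ whenever $\xi$ is a joint eigenvector with eigenvalue $\lambda$. The next proof restricts $\varphi$ to the curve $\det(F+F^*p-s)=0$, in the spirit of \cite{AM05,PS}.

\begin{lemma}\label{le:matrix}
If such a pair satisfies $(I-P^*P,S-S^*P)\in\Gamma_H(K)$, then $\|\varphi(S,P)\|\le\|\varphi\|_\infty$ for every bounded holomorphic $\varphi:G_K\to\M_m$.
\end{lemma}

\begin{proof}
Take $\gamma$, $F$ and $J_0$ as in the proof of Theorem \ref{th:dil}. Replacing $S$ by $rS$ with $0<r<1$ replaces $F$ by $rF$ and keeps the joint eigenvalues in $G_K$. Since $\varphi(rS,P)\to\varphi(S,P)$ as $r\to1$, we may assume that the numerical range of $F$ lies in $\inter K$.

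For $z\in\D$, an eigenvalue $s$ of $F+F^*z$ has the form $f+\bar fz$ with $f$ in the numerical range of $F$. Hence $(s,z)\in G_K$. The Riesz--Dunford calculus in the first variable therefore defines a holomorphic function
\[
\Psi(z)=\varphi(F+F^*z,\,z)
\]
on $\D$, whose values are operators on $\C^m\otimes E$.

We claim that $\|\Psi\|_\infty\le\|\varphi\|_\infty$. The entire matrix function $e^{-i\theta/2}F+e^{i\theta/2}F^*$ is Hermitian for real $\theta$. By Rellich's theorem \cite[Chapter II, \S6]{Ka}, near any real $\theta_0$ it is diagonalized by a holomorphic matrix function $V(\theta)$ that is unitary for real $\theta$. For $z=e^{i\theta}\in\D$ with $\theta$ near $\theta_0$, the matrix $I\otimes V(\theta)$ conjugates $\Psi(z)$ to a direct sum of values of $\varphi$. Thus
\[
\|\Psi(z)\|\le\|V(\theta)\|\,\|V(\theta)^{-1}\|\,\|\varphi\|_\infty,
\]
and the right-hand side tends to $\|\varphi\|_\infty$ as $\theta\to\theta_0$. The maximum principle proves the claim.

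Let $\xi$ be a joint eigenvector with eigenvalue $\lambda=(s,p)$. By \eqref{eq:fund}, $(F+F^*p)\gamma\xi=s\gamma\xi$. Hence $\Psi(p)(x\otimes\gamma\xi)=\varphi(\lambda)x\otimes\gamma\xi$. Let $M_\Psi$ be multiplication by $\Psi$ on $L^2(\T,\C^m\otimes E)$. The operator $(I\otimes\Pi)M_\Psi$ sends $\sum_n p^n\zeta^{-n}e$ to $\sum_np^n\zeta^{-n}\Psi(p)e$. Since $J_0\xi=\sum_np^n\zeta^{-n}\gamma\xi$, we conclude that
\[
(I\otimes J_0)\,\varphi(S,P)=(I\otimes\Pi)M_\Psi(I\otimes J_0).
\]
As $P^n\to0$, the map $J_0$ is an isometry, and the lemma follows.
\end{proof}

\subsection{Interpolation}
Let $E=E_1\oplus\dots\oplus E_N$ be finite-dimensional, with some summands possibly zero. Let $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ be a unitary on $\C^m\oplus E$. Its \textbf{transfer function} is
\begin{equation}\label{eq:transfer}
\Theta(z)=A+BZ(I-DZ)^{-1}C,\qquad Z=z_1I_{E_1}\oplus\dots\oplus z_NI_{E_N},\quad z\in\D^N.
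\end{equation}
With $u=(I-DZ)^{-1}Cx$, the unitary maps $(x,Zu)$ to $(\Theta x,u)$. Hence
\begin{equation}\label{eq:contr}
\|x\|^2-\|\Theta x\|^2=\|u\|^2-\|Zu\|^2\ge0.
\end{equation}

\begin{theorem}\label{th:pick}
Let $\lambda_1,\dots,\lambda_n\in G_K$ be distinct and let $W_1,\dots,W_n\in\M_m$. The following are equivalent:
\begin{enumerate}[\rm(a)]
\item there is a holomorphic $\varphi:G_K\to\M_m$ with $\|\varphi\|_\infty\le1$ and $\varphi(\lambda_i)=W_i$ for all $i$;
\item there are distinct $b_1,\dots,b_N\in\ext K^\circ$ and positive semidefinite block matrices $[Y^{(j)}_{ik}]_{i,k}$ such that, for all $i,k$,
\[
I-W_i^*W_k=\sum_{j=1}^N\big(1-\overline{\Phi_{b_j}(\lambda_i)}\,\Phi_{b_j}(\lambda_k)\big)Y^{(j)}_{ik};
\]
\item the problem in {\rm(a)} has a solution $\Theta(\Phi_{b_1},\dots,\Phi_{b_N})$, where $\Theta$ is a transfer function and $b_1,\dots,b_N\in\ext K^\circ$ are distinct.
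\end{enumerate}
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b) Write $\lambda_i=(s_i,p_i)$. For a block matrix $Y=[Y_{ik}]$ let $h_b\circ Y=[h_b(\lambda_i,\lambda_k)Y_{ik}]$. Let $\mathcal C$ be the convex cone generated by the matrices $h_b\circ Y$ with $b\in K^\circ$ and $Y\succeq0$. The generators with $\tr Y=1$ form a compact set on which the trace is strictly positive, by Lemma \ref{le:domain}(a). So $\mathcal C$ is closed. It contains all positive semidefinite matrices, because $[(1-\bar p_ip_k)^{-1}]_{i,k}\succeq0$.

Suppose that $M=[I-W_i^*W_k]$ is not in $\mathcal C$. Then there is a Hermitian matrix $\Xi$ with $\tr(\Xi X)\ge0$ for all $X\in\mathcal C$ and $\tr(\Xi M)<0$. We have $\Xi\succeq0$, and after adding a small multiple of the identity we may assume $\Xi\succ0$. Let $H$ be a Hilbert space with a basis $e_{i\alpha}$, $1\le i\le n$, $1\le\alpha\le m$, such that $\ip{e_{k\beta}}{e_{i\alpha}}=\Xi_{k\beta,i\alpha}$. Define $Se_{i\alpha}=s_ie_{i\alpha}$ and $Pe_{i\alpha}=p_ie_{i\alpha}$. For $\xi=\sum x_{i\alpha}e_{i\alpha}$ and $Y=[\bar x_{i\alpha}x_{k\beta}]$,
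\[
\Big\langle\big(I-P^*P-\re(\bar b(S-S^*P))\big)\xi,\ \xi\Big\rangle=\tr\big(\Xi\,(h_b\circ Y)\big)\ge0.
\]
By Lemmas \ref{le:cone} and \ref{le:matrix}, $\|\varphi(S,P)\|\le1$. Let $\epsilon_\alpha$ be the standard basis of $\C^m$ and put $u=\sum_{i,\alpha}\epsilon_\alpha\otimes e_{i\alpha}$. Then
\[
\tr(\Xi M)=\|u\|^2-\|\varphi(S,P)u\|^2\ge0,
\]
a contradiction. So $M\in\mathcal C$.

Since $h_b$ is affine in $b$, we can write $M=\sum_jh_{b_j}\circ Y_j$ with distinct extreme points $b_j$ and $Y_j\succeq0$. By \eqref{eq:id}, multiplying the $(i,k)$ block of $Y_j$ by $\frac14\overline{(2-\bar b_js_i)}(2-\bar b_js_k)$ gives (b).

(b)$\Rightarrow$(c) Factor $Y^{(j)}_{ik}=u_{ji}^*u_{jk}$ with $u_{jk}:\C^m\to E_j$ and $E_j$ finite-dimensional. Let $u_k$ be the column formed by the $u_{jk}$, and let $Z_k=\bigoplus_j\Phi_{b_j}(\lambda_k)I_{E_j}$. Then (b) reads
\[
I+(Z_iu_i)^*(Z_ku_k)=W_i^*W_k+u_i^*u_k.
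\]
So some unitary on $\C^m\oplus E$ maps $(x,Z_ku_kx)$ to $(W_kx,u_kx)$ for all $x$ and $k$. Eliminating $u_k$ gives $W_k=A+BZ_k(I-DZ_k)^{-1}C$.

(c)$\Rightarrow$(a) This follows from \eqref{eq:contr} and Lemma \ref{le:domain}(a).
\end{proof}

\begin{corollary}\label{cor:approx}
Every holomorphic $\varphi:G_K\to\M_m$ with $\|\varphi\|_\infty\le1$ is a locally uniform limit of functions $\varphi_n$ of the form in Theorem \ref{th:pick}{\rm(c)}, with $\varphi_n(0)=\varphi(0)$.
\end{corollary}

\begin{proof}
Interpolate $\varphi$ on an increasing sequence of finite sets that contain $0$ and have dense union, and apply Montel's theorem.
\end{proof}

\begin{corollary}\label{cor:hinf}
Let $\Omega\subseteq\C^2$ be biholomorphic to some $G_K$, and let $T$ be a commuting pair with Taylor spectrum in $\Omega$. If $\|\varphi(T)\|\le\|\varphi\|_\infty$ for all bounded holomorphic $\varphi:\Omega\to\C$, then the same holds for matrix-valued $\varphi$.
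\end{corollary}

\begin{proof}
The map $\varphi\mapsto\varphi(T)$ is a unital homomorphism that is continuous for locally uniform convergence \cite{Ta}. Regard the $\Phi_b$ as functions on $\Omega$. The operators $\Phi_b(T)$ are contractions by hypothesis. For $r<1$, summing the Neumann series shows that the value of $\Theta(r\Phi_{b_1},\dots,r\Phi_{b_N})$ at $T$ is given by \eqref{eq:transfer} with a strict contraction $Z$. By \eqref{eq:contr} this value is a contraction. Now let $r\to1$ and use Corollary \ref{cor:approx}.
\end{proof}

By Example \ref{ex:tube}, the corollary applies to the tube over a triangle.

\section{Exposed points and classification}\label{sec:class}

In this section we recover $K$ from the complex structure of $G_K$. We first show that the $\Phi_b$ attached to exposed points are determined by their derivatives at the origin, so that biholomorphisms permute them. Agler and Young \cite{AY08} used a related intrinsic description of the $\Phi_b$ to find the automorphisms of $\mathbb G$.

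\subsection{Exposed derivatives}
Let $\mathcal S_K$ be the set of holomorphic $\varphi:G_K\to\D$ with $\varphi(0)=0$, and put
\[
d\varphi=\big(\partial_p\varphi(0),\ -2\partial_s\varphi(0)\big)\in\C^2.
\]
Then $d\Phi_b=(1,b)$. Let $B_K$ be the convex hull of $\{\omega(1,b)\mid\omega\in\T,\ b\in K^\circ\}$. It is compact, and $\{1\}\times K^\circ$ is one of its faces. Its extreme points are therefore the points $\omega(1,b)$ with $b\in\ext K^\circ$. Its exposed points are the points $\omega(1,b)$ with $b$ in some subset
\[
\mathcal E_K\subseteq\ext K^\circ.
\]
By Straszewicz's theorem, $\mathcal E_K$ is dense in $\ext K^\circ$. Hence $K^\circ$ is the closed convex hull of $\mathcal E_K$. The set $\mathcal E_K$ has at least three points, and exactly three if and only if $K$ is a triangle. No three of its points are collinear.

\begin{proposition}\label{pr:exposed}
We have $\{d\varphi\mid\varphi\in\mathcal S_K\}=B_K$. If $b\in\mathcal E_K$, then $\Phi_b$ is the only $\varphi\in\mathcal S_K$ with $d\varphi=(1,b)$.
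\end{proposition}

\begin{proof}
Convex combinations of the functions $\omega\Phi_b$ realize every point of $B_K$. Conversely, let $\varphi\in\mathcal S_K$ and take $\varphi_n$ as in Corollary \ref{cor:approx}. We suppress the dependence of $B,C,D$ and the $b_j$ on $n$. Since $A=\varphi_n(0)=0$, the row $B$ and the column $C$ are unit vectors. If $B_j,C_j$ are their components in $E_j$, then
\[
d\varphi_n=\sum_jB_jC_j\,(1,b_j),\qquad\sum_j|B_jC_j|\le1.
\]
So $d\varphi_n\in B_K$, and hence $d\varphi\in B_K$.

Now suppose that $d\varphi=(1,b)$ with $b\in\mathcal E_K$. Choose a complex linear functional $\ell$ such that $\re\ell\le1$ on $B_K$, with equality only at $(1,b)$. As $B_K$ is invariant under $\T$, we have $|\ell|\le1$ on it. Consider the probability measures $\mu_n=\sum_j\|C_j\|^2\delta_{b_j}$ on $K^\circ$.

The first coordinate of $d\varphi_n$ is $BC$, so $BC\to1$. This has two consequences. First, $\|B^*-C\|\to0$. Second, $DC\to0$, because $|BC|^2+\|DC\|^2=1$ by unitarity. We also have
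\[
\Big|\ell(d\varphi_n)-\int\ell(1,c)\,d\mu_n(c)\Big|\le\|B^*-C\|.
\]
Thus $\int\re\ell(1,c)\,d\mu_n(c)\to1$, and so $\mu_n\to\delta_b$ weakly.

Fix $\lambda\in G_K$ and put $Z=\bigoplus_j\Phi_{b_j}(\lambda)I_{E_j}$. Then $\|Z\|\le\max_{c\in K^\circ}|\Phi_c(\lambda)|<1$, and
\[
\|ZC-\Phi_b(\lambda)C\|^2=\int|\Phi_c(\lambda)-\Phi_b(\lambda)|^2\,d\mu_n(c)\to0.
\]
Hence $BZC\to\Phi_b(\lambda)$ and $DZC\to0$. It follows that
\[
\varphi_n(\lambda)=BZC+BZ(I-DZ)^{-1}DZC\to\Phi_b(\lambda).\qedhere
\]
\end{proof}

\subsection{The classification}
We need one fact about the relation \eqref{eq:three}. For non-collinear $b_1,b_2,b_3$, solving it for $z_3$ gives $\Phi_{b_3}=r(\Phi_{b_1},\Phi_{b_2})$ near $0$, where
\begin{equation}\label{eq:r}
r(x,y)=-\frac{\alpha_1x+\alpha_2y+\bar\alpha_3xy}{\alpha_3+\bar\alpha_2x+\bar\alpha_1y}.
\end{equation}

\begin{lemma}\label{le:base}
The fraction \eqref{eq:r} is in lowest terms. Its numerator and denominator have exactly two common zeros in $\C^2$, namely
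\[
(\kappa,\kappa)\ \text{ with }\ \kappa=\frac{b_2-b_1}{\bar b_2-\bar b_1},\qquad\text{and}\qquad\Big(\frac{b_3-b_1}{\bar b_3-\bar b_1},\ \frac{b_3-b_2}{\bar b_3-\bar b_2}\Big).
\]
\end{lemma}

\begin{proof}
All $\alpha_j$ are nonzero, so the numerator is an irreducible quadratic. It therefore has at most two zeros on the line where the denominator vanishes. Since $\alpha_1+\alpha_2+\alpha_3=0$, substitution shows that the two given points are common zeros. They are distinct because $b_1,b_2,b_3$ are not collinear.
\end{proof}

\begin{theorem}\label{th:class}
The domains $G_K$ and $G_L$ are biholomorphic if and only if $K\sim L$. None of them is biholomorphic to $\D^2$.
\end{theorem}

\begin{proof}
One implication is Lemma \ref{le:proj}. For the other, let $\psi:G_K\to G_L$ be a biholomorphism. By the same lemma we may assume $\psi(0)=0$.

Composition with $\psi$ is a bijection $\mathcal S_L\to\mathcal S_K$, and $d(\varphi\circ\psi)=Q\,d\varphi$ for an invertible complex matrix $Q$. By Proposition \ref{pr:exposed}, $QB_L=B_K$, so $Q$ maps exposed points onto exposed points. Hence there are a bijection $b'\mapsto b$ from $\mathcal E_L$ onto $\mathcal E_K$ and numbers $\omega(b')\in\T$ with $Q(1,b')=\omega(b')(1,b)$. The uniqueness in Proposition \ref{pr:exposed} gives
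\begin{equation}\label{eq:perm}
\Phi_{b'}\circ\psi=\omega(b')\,\Phi_b\qquad(b'\in\mathcal E_L).
\end{equation}

If $\mathcal E_L$ has three points, then $K$ and $L$ are triangles, and any two triangles are equivalent. So assume that it has at least four points. We claim that $\omega$ is constant.

Take distinct $b_1',\dots,b_4'\in\mathcal E_L$, with corresponding $b_j\in\mathcal E_K$ and $\omega_j=\omega(b_j')$. For $j=3,4$, let $r_j$ and $r_j'$ be the functions \eqref{eq:r} of the triples $(b_1,b_2,b_j)$ and $(b_1',b_2',b_j')$. The functions $\Phi_{b_1},\Phi_{b_2}$ are local coordinates at $0$, so \eqref{eq:perm} gives the identities of rational functions
\[
r_j'(\omega_1x,\omega_2y)=\omega_j\,r_j(x,y)\qquad(j=3,4).
\]
Let $I_j$ and $I_j'$ be the two-point sets that Lemma \ref{le:base} attaches to $r_j$ and $r_j'$. Since the fractions are in lowest terms, the map $(x,y)\mapsto(\omega_1x,\omega_2y)$ takes $I_j$ onto $I_j'$. As $b_1,b_3,b_4$ are not collinear, $I_3\cap I_4=\{(\kappa,\kappa)\}$. Likewise $I_3'\cap I_4'=\{(\kappa',\kappa')\}$. Therefore $\omega_1\kappa=\kappa'=\omega_2\kappa$, and $\omega_1=\omega_2$. Since $b_1',b_2'$ were arbitrary, the claim follows.

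Now $(1,b)=\bar\omega Q(1,b')$ for all $b'\in\mathcal E_L$. So $b=ab'+c$ for fixed $a,c\in\C$ with $a\neq0$. Taking closed convex hulls gives $K^\circ=aL^\circ+c$. The dual cone of $C_K$ is
\[
\{t(-\re b,-\im b,1)\mid t\ge0,\ b\in K^\circ\}.
\]
Thus the dual cones of $C_L$ and $C_K$ are related by a linear map of determinant $|a|^2>0$. Passing to the inverse transpose, we obtain $K\sim L$.

Finally, suppose that $G_K$ is biholomorphic to $\D^2$. Since $\D^2$ is homogeneous, we may assume that $0$ goes to $0$. By the Schwarz lemma, the derivatives at $0$ of the holomorphic maps $\D^2\to\D$ vanishing at $0$ form the unit ball of $\ell_1^2$. The exposed points of this ball form two orbits of $\T$, while those of $B_K$ form at least three. This is a contradiction.
\end{proof}

The convex bodies equivalent to the disc are the ellipses, so the proof of Theorem \ref{thmA} is complete. Already the polygons with $N\ge5$ sides give a family of inequivalent domains depending on $2N-8$ real parameters.

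\section{Norm-preserving extensions in polydiscs}\label{sec:ext}

For a polygon only finitely many functions $\Phi_b$ occur in Theorem \ref{th:pick}. We use them to embed $G_K$ in a polydisc.

\begin{theorem}\label{th:ext}
Let $K$ be a polygon, and let $b_1,\dots,b_N$ be the vertices of $K^\circ$. Put $\iota=(\Phi_{b_1},\dots,\Phi_{b_N}):G_K\to\D^N$ and $V=\iota(G_K)$.
\begin{enumerate}[\rm(a)]
\item $V$ is the set of $z\in\D^N$ for which the $N\times3$ matrix with rows \eqref{eq:row} has rank at most two. It is a closed submanifold of $\D^N$, and $\iota$ is a biholomorphism onto it.
\item Every bounded holomorphic function $V\to\M_m$ has a holomorphic extension to $\D^N$ with the same supremum norm.
\item $V$ is not a holomorphic retract of $\D^N$.
\end{enumerate}
\end{theorem}

\begin{proof}
(b) Let $\varphi:G_K\to\M_m$ be holomorphic with $\|\varphi\|_\infty\le1$. By Corollary \ref{cor:approx}, $\varphi=\lim_n\Theta_n\circ\iota$ for transfer functions $\Theta_n$ on $\D^N$. By Montel's theorem a subsequence of $(\Theta_n)$ converges to a holomorphic $\Theta$ on $\D^N$. Then $\|\Theta\|_\infty\le1$ and $\Theta\circ\iota=\varphi$.

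(a) Applying the previous paragraph to multiples of the coordinates $s$ and $p$ gives a holomorphic left inverse of $\iota$. So $\iota$ is an embedding. It remains to describe $V$, which will also show that it is closed.

The points of $V$ satisfy the rank condition. Conversely, let $z\in\D^N$, and suppose that all the rows \eqref{eq:row} annihilate a nonzero vector $(2w_0,-2w_1,w_2)$. This means that
\begin{equation}\label{eq:hom}
z_j(2w_0-\bar b_jw_2)=2w_1-b_jw_2\qquad(j=1,\dots,N).
\end{equation}
As in \eqref{eq:id}, the function $\eta(b)=|2w_0-\bar bw_2|^2-|2w_1-bw_2|^2$ is real affine in $b$. By \eqref{eq:hom},
\[
\eta(b_j)=(1-|z_j|^2)\,|2w_0-\bar b_jw_2|^2\ge0.
\]
If $\eta(b_j)=0$, then $2w_0=\bar b_jw_2$ and $2w_1=b_jw_2$. In that case $w_2\ne0$, so it occurs for at most one $j$. It also forces $\eta(0)=4(|w_0|^2-|w_1|^2)=0$. But $0$ is a convex combination of the vertices with strictly positive weights, so $\eta(0)>0$. Hence $\eta(b_j)>0$ for all $j$, and $w_0\neq0$. By Lemma \ref{le:domain}(a), the point $\lambda=(w_2/w_0,w_1/w_0)$ lies in $G_K$, and $z=\iota(\lambda)$ by \eqref{eq:hom}.

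(c) By a theorem of Heath and Suffridge \cite{HS}, a holomorphic retract of $\D^N$ is, after a permutation of the coordinates, the graph of a holomorphic map defined on a polydisc. A two-dimensional retract is thus biholomorphic to $\D^2$, and Theorem \ref{th:class} excludes this.
\end{proof}

\begin{corollary}\label{cor:tridisc}
Every bounded holomorphic function $\mathcal K\to\M_m$ extends to $\D^3$ with the same supremum norm, and $\mathcal K$ is not a retract of $\D^3$.
\end{corollary}

\begin{proof}
Let $K^\circ$ be the triangle with vertices $b_j=e^{2\pi ij/3}/\sqrt3$. By Theorem \ref{th:ext}(a), $V$ is the surface in $\D^3$ defined by \eqref{eq:three}. Here $|\alpha_j|=1$ for all $j$. Put $c=-\overline{\alpha_1\alpha_2\alpha_3}$ and $x_j=c\alpha_jz_j$. Multiplied by $c$, equation \eqref{eq:three} becomes
\[
x_1+x_2+x_3-(x_2x_3+x_3x_1+x_1x_2)=0.
\]
So a rotation of the coordinates takes $V$ onto the surface \eqref{eq:K}, and Theorem \ref{th:ext} applies.
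\end{proof}

\begin{remark}
That $\mathcal K$ is not a retract is due to \cite{KZ}. The new assertion is the extension property. It shows that the theorem of Agler and McCarthy on the bidisc \cite{AM03} has no analogue in any polydisc of dimension $N\ge3$, even for smooth connected algebraic subvarieties and matrix-valued functions.
\end{remark}

\end{document}
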